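\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\1}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\title{Maximum of $L$-functions in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fyodorov, Hiary and Keating predicted that the maximum of $\log|\zeta|$ on a typical unit interval, and that of the log-characteristic polynomial of a Haar unitary matrix, is $\log N-\frac34\log\log N$ up to bounded fluctuations, where $N$ is proportional to the density of zeros. We prove this prediction for general families of $L$-functions. Apart from mild conditions on the Euler product, the only inputs are the Riemann hypothesis and orthogonality of the coefficients up to an arbitrarily small power of the conductor. No mean value of the $L$-functions is used.

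The result is unconditional over a fixed finite field, for twists of automorphic $L$-functions of any degree and for hyperelliptic curves. Over $\mathbb Q$ it holds for $L$-functions of any degree under the Riemann and Ramanujan hypotheses. It also holds for every ensemble of unitary, orthogonal or symplectic matrices whose trace moments agree with those of Haar measure up to degree $\delta N$, a range which cannot be shortened. The argument of the $L$-function is covered as well, which gives the discrepancy of its zeros up to a tight error.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $L(s)$ be drawn at random from a family of $L$-functions whose logarithmic conductor has size $N$, or let it be the characteristic polynomial of a random $N\times N$ unitary matrix. We are interested in the largest values of $\log L$ on a bounded piece of the critical line as $N\to\infty$. Their predicted height is
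\[
m_N=\log N-\tfrac34\log\log N .
\]

\begin{conj}[Fyodorov--Hiary--Keating \cite{FHK,FK}]
If $U$ is Haar distributed on ${\rm U}(N)$, then $\max_h\log|\det(1-e^{-ih}U)|-m_N$ converges in distribution. So does $\max_{|h|\le1}\log|\zeta(\frac12+i\tau+ih)|-m_N$, where $\tau$ is uniform on $[T,2T]$ and $N=\log T$.
\end{conj}

Write $W_N=m_N+O_\P(1)$ when $W_N-m_N$ is tight. The first half of the conjecture is now a theorem, and the second is known in the form $m_N+O_\P(1)$. The two proofs rest on special features: independent Verblunsky coefficients in one case, and the twisted fourth moment of $\zeta$ in the other. A general family of $L$-functions offers neither. Our main result is that neither is needed.

Throughout, $\sigma$ is a fixed complex number with $|\sigma|=1$ and $\Re\sigma\ge0$. The choices $\sigma=1$ and $\sigma=\pm i$ give $\log|L|$ and $\mp\arg L$. The logarithm is continued from the right, and zeros are omitted from suprema.

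\begin{thm}\label{thm:ff}
Fix a prime power $q$, and choose $L$ in one of the following ways.
\begin{itemize}
\item[(a)] Fix a unitary cuspidal automorphic representation $\pi$ of ${\rm GL}(d)$ over $\mathbb F_q(T)$ which is not isomorphic to its twist by a nontrivial character $|\det|^{it}$. Let $\chi$ be uniform among the nontrivial characters modulo an irreducible polynomial of degree $N$, and let $L(s)=L(s,\pi\otimes\chi)$.
\item[(b)] Let $q$ be odd and $N=2g$. Let $D$ be uniform among the monic squarefree polynomials of degree $2g+1$, and let $L(s)$ be the numerator of the zeta function of the curve $y^2=D(x)$.
\end{itemize}
Then, as $N\to\infty$,
\[
\sup_{h\in\R}\ \Re\big(\sigma\log L(\tfrac12+ih)\big)=m_N+O_\P(1).
\]
\end{thm}

Case (a) with $d=1$ and $\pi$ trivial is the family of Dirichlet $L$-functions. Over $\mathbb Q$ we obtain the same conclusion under the standard hypotheses.

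\begin{thm}\label{thm:nf}
Fix a unitary cuspidal automorphic representation $\pi$ of ${\rm GL}(d)$ over $\mathbb Q$ which is tempered at every place. Choose $L$ in one of the following ways.
\begin{itemize}
\item[(a)] $L(s)=L(s+i\tau,\pi)$, with $\tau$ uniform on $[T,2T]$ and $N=\log T$. Here $L(s,\pi)$ is assumed entire, which only excludes the shifts of $\zeta$.
\item[(b)] $L(s)=L(s,\pi\otimes\chi)$, with $\chi$ uniform among the nontrivial characters modulo a prime $\mathfrak m$, and $N=\log\mathfrak m$.
\end{itemize}
Assume the Riemann hypothesis for these $L$-functions and for $L(s,\pi\times\tilde\pi)$. Then
\[
\sup_{|h|\le1}\ \Re\big(\sigma\log L(\tfrac12+ih)\big)=m_N+O_\P(1).
\]
\end{thm}

For matrices, the result says that finitely many trace moments, linear in $N$ in degree, already force the asymptotics.

\begin{thm}\label{thm:mat}
Fix $\delta>0$. Let $G_N$ be ${\rm U}(N)$, ${\rm O}(N)$ or, for even $N$, ${\rm USp}(N)$. Let $U$ be a random element of $G_N$ such that
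$\E\prod_j\Tr U^{k_j}$ is within $e^{-\delta N}$ of its value under Haar measure, for all nonzero integers $k_j$ with $\sum_j|k_j|\le\delta N$. Then
\[
\sup_{h\in\R}\ \Re\big(\sigma\log\det(1-e^{-ih}U)\big)=m_N+O_\P(1).
\]
\end{thm}

Both the hypothesis and the conclusion are best possible. Let $U$ be the direct sum of a Haar matrix of size $t<N/2$ and a cyclic permutation matrix of size $N-t$. Its trace moments agree with those of Haar measure on ${\rm U}(N)$ up to degree $t$, by \cite{DS,DE}. Its maximum for $\sigma=1$ is at most $m_t+O_\P(1)$ when $t\to\infty$. So $\delta N$ cannot be replaced by $o(N)$. Now take $t=\lfloor\delta N\rfloor$, with $\delta$ small, for odd $N$, and Haar measure for even $N$. The hypothesis holds and there is no limit in distribution. We do not prove convergence in distribution for the arithmetic families, and this example shows that it would require other inputs.

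\subsection{Relations to Previous Works}
For Haar unitary matrices, Arguin, Belius and Bourgade \cite{ABB} proved the leading order by finding an approximate branching random walk in the traces of powers. Paquette and Zeitouni \cite{PZ1} obtained the second order. Tightness is due to Chhaibi, Madaule and Najnudel \cite{CMN}, and convergence in law to Paquette and Zeitouni \cite{PZ2}. The limit was identified by Lambert, Najnudel, Paquette and Zeitouni \cite{LNPZ}. The works \cite{CMN,PZ2,LNPZ} use Verblunsky coefficients. Theorem \ref{thm:mat} shows that the traces, as in \cite{ABB}, suffice for tightness.

For $\zeta$, the leading order was proved by Najnudel \cite{Naj} under the Riemann hypothesis, for both the modulus and the argument. For the modulus it was proved unconditionally in \cite{ABBRS}. Harper \cite{Har19} obtained the upper bound to second order. Arguin, Bourgade and Radziwi\l\l\ \cite{ABR1,ABR2} proved tightness unconditionally, with sharp bounds on the right tail. Typical maxima of Dirichlet $L$-functions are studied by Atherfold \cite{Ath}. For hyperelliptic curves over a fixed field, Faifman and Rudnick \cite{FR} proved a central limit theorem for the number of zeros in an arc. We know of no earlier proof of tightness for the families in Theorem \ref{thm:ff}, or for $L$-functions of degree at least two.

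Several ideas below are borrowed. Barriers go back to Bramson \cite{Bra}. From \cite{ABR1,ABR2} we take the encoding of barrier events by polynomials whose degree decreases with the scale, and the design of the second moment argument. Letting the length of the Euler product depend on the point is the method of Soundararajan \cite{Sou} and Harper \cite{Har13} for moments. Bandlimited majorants in the explicit formula are used as in \cite{GG,CS}, and the lower bound by averaging is as in \cite{Naj}. What we add is a way to control, along barrier events and for arbitrary independent coefficients, everything that the barrier does not see (Lemma \ref{lem:box}(b),(c)). This replaces the fourth moment. We also treat the symmetry points of orthogonal and symplectic families.

\medskip
\noindent{\it Notation.} We set $n=\lfloor\log N\rfloor$, and $N$ is always large. Positive constants $c,C$ do not depend on $N$ and may change from line to line. We write $a\lesssim b$ for $a\le Cb$. Fourier transforms are $\hat f(\xi)=\int f(u)e^{-iu\xi}du$.

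\subsection{Outline of the Proof: a General Theorem}
The three theorems are cases of one statement about a random function $\cL(z)$, whose critical line is $\Re z=0$. Fix a compact interval $I$ of positive length, constants $C,\delta>0$, and a finite set $\Sigma\subset\R$ of \emph{symmetry points}, possibly empty. Put
\[
\varrho(h)=\min\big(n,\ \log^+(1/\dist(h,\Sigma))\big).
\]

\medskip
\noindent{\bf (H1) Riemann hypothesis.} Either $\cL(z)=\prod_{j\le N'}(1-e^{i\theta_j-z})$ with $\theta_j$ real and $N'\le CN$, or $\cL(z)=L(\frac12+z,\pi)$. In the second case $\pi$ is a tempered unitary cuspidal representation over $\mathbb Q$, of degree at most $C$ and analytic conductor at most $e^{CN}$, and $L(s,\pi)$ is entire and satisfies the Riemann hypothesis.

\medskip
\noindent{\bf (H2) Euler product.} For $\Re z$ large,
\[
\log\cL(z)=\sum_pa_pe^{-\omega_pz}+\sum_{\omega>0}B(\omega)e^{-\omega z}.
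\]
The frequencies $\omega_p\ge\frac12$ are deterministic and $\#\{p:\omega_p\le x\}\le Ce^{Cx}$. The remainder satisfies $\sum_{\omega\le x}\omega|B(\omega)|\le Cx$ for $x\ge1$. There is a tight family of random variables $\Xi$ with
\[
\Big|\sum_{\omega\le e^j}B(\omega)e^{-i\omega h}\Big|\le\Xi+\tfrac12\varrho(h)\qquad(h\in I,\ j\in\mathbb Z,\ 0\le j\le n-C).
\]

\medskip
\noindent{\bf (H3) Orthogonality.} Give $a_p$ and $\bar a_p$ the weight $\omega_p$. There is a \emph{model}, with expectation $\bE$, in which the $a_p$ are independent and centered, such that
\[
|\E F-\bE F|\le Ce^{-\delta N}\quad\text{for every monomial $F$ in the $a_p,\bar a_p$ of total weight at most $\delta N$.}
\]
In the model, either all $a_p$ are Gaussian with $\bE|a_p|^2\le b_p^2$, or all satisfy $|a_p|\le b_p\le Ce^{-\delta\omega_p}$. The numbers $b_p$ satisfy $\sum_{x<\omega_p\le ex}b_p^2\le C$ for all $x>0$.

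\medskip
\noindent{\bf (H4) Covariance.} Uniformly for $x\ge1$ and $h,h'\in I$,
\begin{gather*}
\sum_{\omega_p\le x}\omega_p\bE|a_p|^2=x+O(1),\qquad
\sum_{\omega_p\le x}\omega_p\bE|a_p|^2e^{i\omega_p(h-h')}=O\Big(\frac1{|h-h'|}\Big),\\
\sum_{\omega_p\le x}\omega_p\bE a_p^2\,e^{-i\omega_p(h+h')}=O\Big(1+\frac1{\dist(\frac{h+h'}2,\Sigma)}\Big).
\end{gather*}

\begin{thm}\label{thm:main}
Assume (H1)--(H4) and let $\Phi(h)=\Re(\sigma\log\cL(ih))$. Then $\sup_I\Phi=m_N+O_\P(1)$.
\end{thm}

The proof has two steps. In the first (Section \ref{sec:sums}) we study the sums over $p$ truncated at frequency $N/\lambda$. Grouped into blocks of frequencies, they behave like a branching random walk with $n$ generations. The difficulty is in the last blocks, for which (H3) supplies only boundedly many moments. We show that, given the path of the earlier blocks, the rest of the truncated sum exceeds $\lambda$ with probability at most $e^{-c\lambda\log\lambda}$.

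In the second step (Section \ref{sec:ext}) the explicit formula bounds $\Phi$ by the truncated sum plus $C\lambda$, for every $\lambda$. A loss of $C\lambda$ in height multiplies the expected number of high points by $e^{O(\lambda)}$, which the previous probability absorbs whatever the value of $C$. This is why the degree of the $L$-function and the value of $\delta$ play no role.

The hypotheses are checked for the families above in Section \ref{sec:fam}. Three technical lemmas are proved in Section \ref{sec:est}.

\subsection{The imaginary part}
If $\cL(z)=\prod_{j\le N'}(1-e^{i\theta_j-z})$, the number of angles $\theta_j$ in an arc $(a,b)$ is
$N'\frac{b-a}{2\pi}+\frac1\pi\Im(\log\cL(ib)-\log\cL(ia))$. The cases $\sigma=\pm i$ therefore determine how evenly the zeros are spread.

\begin{cor}
In Theorems \ref{thm:ff} and \ref{thm:mat}, let $\theta_1,\dots,\theta_{N'}$ be the Frobenius angles or the eigenangles. Then
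\[
\sup_{\text{\rm arcs }A}\Big|\#\{j:\theta_j\in A\}-\frac{N'|A|}{2\pi}\Big|=\frac2\pi\log N-\frac3{2\pi}\log\log N+O_\P(1).
\]
\end{cor}

\section{Maximum of the truncated sums}\label{sec:sums}

For a complex function $w$ on $(0,\infty)$, we call
\[
Z_w(h)=\Re\sum_pw(\omega_p)a_pe^{-i\omega_ph}
\]
a \emph{form}. Block $0$ consists of the $p$ with $\omega_p\le1$, and block $j\ge1$ of those with $e^{j-1}<\omega_p\le e^j$. Let $Y_j$ be the form with $w=\sigma$ on block $j$ and $w=0$ elsewhere, and let $X_k=Y_0+\dots+Y_k$. Partial summation in (H4) gives, for $j\ge1$ and $h,h'\in I$,
\begin{equation}\label{eq:cov}
\bE Y_j(h)^2=\frac12+O\Big(e^{-j}+\frac{e^{-j}}{\dist(h,\Sigma)}\Big),\qquad
|\bE Y_j(h)Y_j(h')|\lesssim\frac{e^{-j}}{|h-h'|}+\frac{e^{-j}}{\dist(\frac{h+h'}2,\Sigma)}.
\end{equation}

Fix a function $v$ on $[0,\infty)$ which vanishes on $(1,\infty)$ and satisfies $|v(x)-\sigma|\le C_vx$. Let $\nu_0$ be a sufficiently large integer constant. For $n/2\le k\le n-\nu_0$ put
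\[
\lambda_k=e^{(n-k)/200},\qquad\Delta_k=N/\lambda_k,\qquad S_k=Z_{v(\cdot/\Delta_k)},\qquad T_k=S_k-X_k .
\]
The $S_k$ are our truncated sums. Call $Z_w$ \emph{$k$-small} if $w$ vanishes beyond $\Delta_k$, $|w|\le C_v+1$, and
\[
|w(\omega)|\le(C_v+1)\lambda_k(\omega/N)^{1/2}\quad\text{for }\omega\le e^k .
\]
Both $T_k$ and $Y_{k+1}$ are $k$-small. We shall often use that, for a Lipschitz function $f\ge0$ on an interval $J$,
\begin{equation}\label{eq:sob}
\sup_Jf\le\frac1{|J|}\int_Jf+\int_J|f'|.
\end{equation}

The next three lemmas are proved in Section \ref{sec:est}. The first is a crude bound for suprema.

\begin{lem}\label{lem:sup}
Let $w$ be bounded by a constant and vanish beyond $\Delta\ge1$. Let $V\ge1$ satisfy $\sum_p|w(\omega_p)|^2b_p^2\le V$. For any interval $J$, any $y>0$ and any integer $K\ge1$ with $K\Delta\le cN$,
\[
\P\Big(\sup_J|Z_w|>y\Big)\le(1+\Delta|J|)\big(CKV/y^2\big)^K .
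\]
\end{lem}

The second compares the increments with Gaussian ones. Given integers $r\ge0$ and $s,k$ with $r+\nu_0\le s<k\le n-\nu_0$, set
\[
R_j=e^{\min(j-r,\,n-j)/100}\qquad(s<j\le n-\nu_0).
\]
As $\nu_0$ is large, $\sum_j1/R_j\le1$. A \emph{cell} at scale $j$ is an interval $[a/R_j,(a+1)/R_j)\subset[-2R_j,2R_j]$ with $a\in\mathbb Z$.

\begin{lem}\label{lem:box}
For each $s<j\le k$, let $\mathbf Y_j$ be either $Y_j(h)$ or $(Y_j(h),Y_j(h'))$. Assume that its covariance in the model has eigenvalues in $[\frac14,1]$, and let $G_j$ be centered Gaussian with this covariance. Let $\mathcal C_j$ be a cell, or a product of two cells, at scale $j$. Put
\[
E=\{\mathbf Y_j\in\mathcal C_j\text{ for all }s<j\le k\},\qquad\mathsf p=\prod_j\P(G_j\in\mathcal C_j).
\]
The following hold up to additive errors $O(e^{-cN})$.
\begin{itemize}
\item[(a)] $\P(E)=\big(1+O(\sum_j1/R_j)\big)\mathsf p$.
\item[(b)] If every $\mathbf Y_j$ is $Y_j(h)$, then $\E[\1_E(e^{-j}Y_j'(h))^2]\lesssim(\log^2R_j+u^4)\,\mathsf p$ for $s<j\le k$ and $u\in\mathcal C_j$.
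\item[(c)] Suppose that every $\mathbf Y_j$ is $Y_j(h)$, that $k\ge n/2$ and that $Z$ is $k$-small. Let $K_k=\lfloor c_0\lambda_k\rfloor$, with $c_0$ a small constant. Then for $K\in\{K_k,K_k+1\}$,
\[
\E\big[\1_E(Z(h)/\lambda_k)^{2K}\big]\lesssim e^{-c\lambda_k\log\lambda_k}\,\mathsf p .
\]
\end{itemize}
\end{lem}

We call $\prod_j\mathcal C_j$ a \emph{box}. For each choice of dimensions there are at most $e^{n^2}$ boxes. The additive errors are therefore $O(e^{-cN})$ even after summing over all boxes and multiplying by a power of $N$. We omit them from now on.

The third lemma collects ballot estimates. For an integer $M\ge1$ put
\[
\alpha=1-\frac{3\log M}{4M}\in[0.7,1],\qquad d_i=\min(i,M-i),\qquad\beta_i=x+4\log(1+d_i).
\]
Let $(\Gamma_i)_{0\le i\le M}$ be a random walk from $0$ whose steps are Gaussian with mean $-\alpha$ and variance $\frac12$.

\begin{lem}\label{lem:walk}
The following hold with absolute constants.
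\begin{itemize}
\item[(a)] For $1\le i\le M$, $x\ge1$ and $z\ge0$,
$\ \P(\Gamma_l\le\beta_l+3\text{ for all }l<i,\ \Gamma_i\ge\beta_i-z)\lesssim e^{-i-\beta_i+3z}$.
\item[(b)] For $0\le i\le M$, $y\ge1$ and $u\ge-y$,
$\ \P(\max_{l\le i}\Gamma_l\le y,\ \Gamma_i\ge u)\lesssim y^2e^{-i-2\alpha u}$.
\item[(c)] There is $C_*$ such that
$\ \P(-C_*(1+d_i)\le\Gamma_i\le C_*-d_i^{1/10}\text{ for all }i\le M)\ge ce^{-M}$.
\end{itemize}
\end{lem}

\subsection{Upper bound}
Let $k_0=n-\lceil200\log(n/\sqrt{\log n})\rceil$, so that $n/\sqrt{\log n}\le\lambda_{k_0}\le2n/\sqrt{\log n}$. Fix a constant $C_1$ and define
\[
\Phi^*(h)=\min_{k_0\le k\le n-\nu_0}\big(S_k(h)+C_1\lambda_k\big).
\]

\begin{prop}\label{prop:ub}
$\displaystyle\lim_{y\to\infty}\limsup_{N\to\infty}\P\Big(\sup_I\big(\Phi^*+\tfrac12\varrho\big)>m_N+y\Big)=0$.
\end{prop}

Call $h$ \emph{$k$-bad} if $|T_k(h)|>\lambda_k$ or $|Y_{k+1}(h)|>\lambda_k$. Let $\Omega$ be the event that no point of $I$ is $k_0$-bad. For a $k$-small form one can take $V\lesssim\log\lambda_k$ in Lemma \ref{lem:sup}. Taking also $K=\lfloor c\lambda_{k_0}\rfloor$, we get
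\[
\P(\Omega^c)\lesssim Ne^{-c\lambda_{k_0}\log\lambda_{k_0}}\to0 .
\]
On $\Omega$, let $k(h)$ be the least $k\in(k_0,n-\nu_0)$ such that $h$ is $k$-bad, and let $k(h)=n-\nu_0$ if there is none. With $k=k(h)$, the point $h$ is not $j$-bad for any $k_0\le j<k$. Hence
\begin{equation}\label{eq:level}
|Y_j(h)|\le\lambda_{j-1}\quad(k_0<j\le k),\qquad\Phi^*(h)\le X_k(h)+C_2\lambda_k .
\end{equation}
Put $C_3=C_2\lambda_{n-\nu_0}$. We first bound $\Phi^*$ on an interval at a given distance from $\Sigma$.

\begin{lem}\label{lem:one}
Let $0\le r\le2k_0-n$, $r+\nu_0\le s\le k_0$ and $M=n-\nu_0-s$. Let $J\subset I$ be an interval of length $O(e^{-r})$ at distance at least $e^{-r-1}$ from $\Sigma$. For $x\ge1$,
\[
\P\Big(\Omega\cap\Big\{\sup_J(\Phi^*-X_s)>\alpha M+x+C_3\Big\}\Big)\lesssim e^{r-s}+e^{2(s-r)-x}+e^{-n}.
\]
\end{lem}

\begin{proof}
{\it Step 1: reduction.} For $s<j\le k_0$, Lemma \ref{lem:sup} with $K=\lceil R_j\rceil$ gives
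\[
\P\Big(\sup_J|Y_j|>R_j/2\Big)\lesssim e^{j-r}(C/R_j)^{R_j}\lesssim e^{r-j},
\]
because either $R_j=e^{(j-r)/100}$ or $R_j\ge\lambda_{k_0}^2\ge n$. For $j>k_0$ we have $j-r>n-j$, so $R_j=\lambda_j^2\ge2\lambda_{j-1}$. By \eqref{eq:level} we may thus assume, at a cost $O(e^{r-s})$, that $|Y_j(h)|\le R_j/2$ for all $h\in J$ and $s<j\le k(h)$.

Put $V_i=X_{s+i}-X_s-\alpha i$. For $1\le i\le M$, $k=s+i$ and $z\ge0$, let $\cA_i(z)$ be the set of $h\in J$ such that
\begin{equation}\label{eq:A}
|Y_j(h)|\le R_j/2\quad(s<j\le k),\qquad V_l(h)\le\beta_l\quad(l<i),\qquad V_i(h)\ge\beta_i-z .
\end{equation}
Suppose that $\Phi^*(h)-X_s(h)>\alpha M+x+C_3$, and write $k=k(h)=s+i$. Then $V_i(h)\ge x+C_3-C_2\lambda_k$ by \eqref{eq:level}. If $V_l(h)\ge\beta_l$ for some $l\le i$, then $h\in\cA_l(0)$ for the first such $l$. This is always the case when $k=n-\nu_0$, since $\beta_M=x$. Otherwise $k<n-\nu_0$, so $h$ is $k$-bad, and $h\in\cA_i(C\lambda_k)$ because $d_i\le200\log\lambda_k$. It remains to bound the probabilities of
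\begin{itemize}
\item[(i)] $\cA_i(0)\ne\emptyset$ for some $i$;
\item[(ii)] $\cA_i(C\lambda_k)$ contains a $k$-bad point for some $k=s+i\in(k_0,n-\nu_0)$.
\end{itemize}

{\it Step 2: a Lipschitz cutoff.} Fix $i$ and $z$, and let $k=s+i$. Let $\chi(h)=(1-\epsilon(h))_+$, where $\epsilon(h)\ge0$ is the largest amount by which an inequality in \eqref{eq:A} fails. Then $\chi=1$ on $\cA_i(z)$. Also $\chi$ vanishes outside the set $\cA^+$ where \eqref{eq:A} holds up to an error $1$, and almost everywhere
\[
|\chi'|\le\1_{\cA^+}\sum_{s<j\le k}|Y_j'| .
\]
For fixed $h\in J$, cover the event $\{h\in\cA^+\}$ by the boxes that meet it. By \eqref{eq:cov}, $Y_j(h)$ has model variance $\frac12+O(e^{r-j})$. Replacing this variance by $\frac12$ changes the Gaussian measure of a cell by a factor $1+O(R_j^2e^{r-j})=1+O(1/R_j)$. Since $\sum1/R_j\le1$, Lemma \ref{lem:walk}(a) yields
\begin{equation}\label{eq:boxes}
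\sum_{\rm boxes}\mathsf p\lesssim e^{-i-\beta_i+3z}.
\end{equation}
The same bound holds with a factor $1+u^4$ inserted, where $u$ lies in the cell at one given scale. Indeed
$(1+u^4)e^{-u^2}\lesssim e^{-(u-1)^2}+e^{-(u+1)^2}$, so the factor amounts to shifting one step by $\pm1$.

{\it Step 3: the event (i).} Apply \eqref{eq:sob} to $\chi$ with $z=0$, and use $|Y_j'|\le e^j(1+(e^{-j}Y_j')^2)$. Note that $\log R_j\le(s-r)+d_i+(k-j)$. By Lemma \ref{lem:box}(a),(b) and \eqref{eq:boxes},
\[
\P(\cA_i(0)\ne\emptyset)\lesssim\sum_{s<j\le k}e^{j-r}(\log R_j)^2e^{-i-\beta_i}\lesssim e^{2(s-r)-x}(1+d_i)^{-2}.
\]
This is summable in $i$.

{\it Step 4: the event (ii).} Write $\lambda=\lambda_k$ and $K=K_k$, and let $Z$ be $T_k$ or $Y_{k+1}$. Apply \eqref{eq:sob} to $f=\chi\cdot(Z/\lambda)^{2K}$ with $z=C\lambda$. The forms $Z'/N$ and $e^{(n-j)/2}Y_j'/N$, for $j\le k$, are $k$-small, and $\sum_{j\le k}e^{(j-n)/2}\lesssim1$. By Young's inequality, $|f'|$ is therefore at most $C\lambda N\1_{\cA^+}$ times a deterministic convex combination of terms $(\tilde Z/\lambda)^{2K'}$, with $\tilde Z$ a $k$-small form and $K'\in\{K,K+1\}$. Lemma \ref{lem:box}(c) and \eqref{eq:boxes} give
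\[
\E\sup_Jf\lesssim\lambda Ne^{-r}\,e^{-c\lambda\log\lambda}\,e^{-i-x+C\lambda}\lesssim e^{s-r-x}\lambda^{201}e^{C\lambda-c\lambda\log\lambda}.
\]
On the event (ii), $\sup_Jf\ge1$ for some $k$ and one of the two choices of $Z$. The sum over $k$ is $O(e^{s-r-x})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ub}]
Let $r_*=2k_0-n$. For $1\le r\le r_*$, the points of $I$ with $e^{-r-1}\le\dist(h,\Sigma)\le e^{-r}$ form $O(1)$ intervals $J$. For $r=0$ we take those with $\dist(h,\Sigma)\ge e^{-1}$. Fix $\nu\ge\nu_0$ and $y\ge1$, and apply Lemma \ref{lem:one} with
\[
s=r+\nu+\lceil2\log(1+r)\rceil,\qquad x=y+r/8 .
\]
The probabilities add up to $O(e^{-\nu}+e^{2\nu-y})+o(1)$. By Lemma \ref{lem:sup} with $K=5$, the probability that $\sup_JX_s>y+r/8$ for one of these intervals is at most
\[
C\sum_re^{s-r}\frac{(1+s)^5}{(y+r)^{10}}\le C_\nu y^{-2}.
\]
Next,
\[
\alpha M\le n-r-\tfrac34\log(n-r)\le m_N-r+\tfrac34\log(1+r)+C,
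\]
and $\varrho\le r+1$ on $J$. Outside the exceptional events, on every such $J$,
\[
\Phi^*+\tfrac12\varrho\le m_N+2y-\tfrac r4+\tfrac34\log(1+r)+C\le m_N+2y+C .
\]

The remaining points lie in $O(1)$ intervals of length $O(e^{-r_*})$, and $e^{k_0-r_*}\lesssim n^{200}$. Lemma \ref{lem:sup} with $K=300$ shows that $X_{k_0}\le n/10$ on these intervals with probability $1-o(1)$. On $\Omega$ we then have $\Phi^*+\frac12\varrho\le n/10+C\lambda_{k_0}+n/2<m_N$ there. To conclude, let $N$, then $y$, then $\nu$ tend to infinity.
\end{proof}

\subsection{Lower bound}
\begin{prop}\label{prop:lb}
Let $I'\subset I\setminus\Sigma$ be a compact interval of positive length, and let $\varepsilon>0$. There are $\nu\ge\nu_0$ and $y>0$ such that, for large $N$,
\[
\P\Big(\sup_{I'}S_{n-\nu}\ge m_N-y\Big)\ge1-\varepsilon .
\]
\end{prop}

\begin{proof}
Take $r=0$, $s=\nu$, $k=n-\nu$ and $M=n-2\nu$, with $\nu$ large. Implied constants in this proof do not depend on $\nu$. Let $\tilde Y_j=\lfloor R_jY_j\rfloor/R_j$ and $\tilde V_i=\sum_{l=1}^i(\tilde Y_{\nu+l}-\alpha)$. With $C_4=C_*+1$, call $h$ \emph{good} if
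\[
-C_4(1+d_i)\le\tilde V_i(h)\le C_4-d_i^{1/10}\qquad(0\le i\le M).
\]
This forces $|Y_{\nu+i}(h)|\lesssim1+d_i$, while $R_{\nu+i}=e^{(\nu+d_i)/100}$. So the event that $h$ is good is a disjoint union of boxes. Let $P$ be its probability when the $Y_j(h)$ are replaced by independent centered Gaussians of variance $\frac12$. Then $P\ge ce^{-M}$ by Lemma \ref{lem:walk}(c). By Lemma \ref{lem:box}(a) and \eqref{eq:cov},
\[
\P(h\text{ is good})=(1+O(e^{-\nu/100}))P\qquad(h\in I').
\]
Let $\mathcal H=I'\cap e^{-(n-\nu)}\mathbb Z$, and let $\mathcal N$ be the number of good points of $\mathcal H$. We estimate $\E\mathcal N^2$.

For distinct $h,h'\in\mathcal H$, the model covariance of $(Y_{\nu+i}(h),Y_{\nu+i}(h'))$ is $\frac12{\rm Id}+O(\varepsilon_i)$, where $\varepsilon_i=e^{-\nu-i}/|h-h'|$. Suppose $\varepsilon_i$ is below a small constant. At points of size $O(1+d_i)$, the Gaussian density with this covariance then differs from the one with covariance $\frac12{\rm Id}$ by a factor $\exp(O(\varepsilon_i(1+d_i)^2))$.

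{\it Distant pairs.} If $|h-h'|\ge e^{-\nu/2}$, then $\sum_i\varepsilon_i(1+d_i)^2\lesssim e^{-\nu/2}$. By Lemma \ref{lem:box}(a), both points are good with probability $(1+O(e^{-\nu/100}))P^2$.

{\it Close pairs.} If $0<|h-h'|<e^{-\nu/2}$, let $b=\max(0,\lceil\log(1/|h-h'|)\rceil-\nu)\le M$. For $h=h'$ let $b=M$. The proportion of pairs that are close with a given $b$ is $O(e^{-\nu/2-b})$. Put
\[
l=\min\big(M,\ b+\lceil3\log(2+d_b)\rceil+C_5\big),
\]
with $C_5$ a large integer. For $i>l$ the number $\varepsilon_i\le e^{b-i}$ is small, and $\sum_{i>l}\varepsilon_i(1+d_i)^2\lesssim1$. If $h'$ is good, then its increments after time $l$ are $O(1+d_i)$ and satisfy
\[
\max_{l\le i\le M}\big(\tilde V_i(h')-\tilde V_l(h')\big)\le2C_4(1+d_l),\qquad\tilde V_M(h')-\tilde V_l(h')\ge d_l^{1/10}-2C_4 .
\]
We keep only these conditions on $h'$, and all the conditions on $h$. Apply Lemma \ref{lem:box}(a) in dimension one for $i\le l$ and in dimension two for $i>l$, and then Lemma \ref{lem:walk}(b). This gives
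\[
\P(h,h'\text{ are good})\lesssim P\,e^{-(M-l)}(1+d_l)^2e^{-d_l^{1/10}}\lesssim P^2e^b(1+d_b)^5e^{-d_b^{1/10}} .
\]
Summing over $b$, the close pairs contribute $O(e^{-\nu/2}P^2|\mathcal H|^2)$ to $\E\mathcal N^2$.

Hence ${\rm Var}\,\mathcal N\lesssim e^{-\nu/100}(\E\mathcal N)^2$. By Chebyshev's inequality, $\mathcal N>\frac12\E\mathcal N$ with probability $1-O(e^{-\nu/100})$.

Let $\mathcal N'$ be the number of good $h\in\mathcal H$ with $|T_k(h)|>\lambda_k$. Lemma \ref{lem:box}(c) gives $\E\mathcal N'\lesssim e^{-c\lambda_k\log\lambda_k}\E\mathcal N$, where $\lambda_k=e^{\nu/200}$. So for $\nu$ large, $\mathcal N>\mathcal N'$ with probability at least $1-\varepsilon/2$. In that case some $h\in I'$ satisfies
\[
S_k(h)\ge X_\nu(h)+\alpha M-C_4-\lambda_k .
\]
For fixed $\nu$, $\alpha M-m_N$ is bounded, and $\sup_I|X_\nu|$ is tight by Lemma \ref{lem:sup}. The proposition follows.
\end{proof}

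\section{Extension to the $L$-function}\label{sec:ext}

Write $\log\cL(z)=\sum_\omega A(\omega)e^{-\omega z}$ for the whole series in (H2). Fix an even Schwartz function $\varphi\ge0$ with $\int\varphi=1$ and $\hat\varphi$ supported in $[-1,1]$.

\begin{lem}\label{lem:EF}
Assume (H1). There are functions $v_\pm$, vanishing on $(1,\infty)$ and with $|v_\pm(x)-\sigma|\lesssim x$, such that for $\Delta\ge1$ and $t\in\R$,
\begin{align}
\int\Phi(t+u)\Delta\varphi(\Delta u)\,du&=\Re\sum_\omega A(\omega)e^{-i\omega t}v_-(\omega/\Delta),\label{eq:avg}\\
\Phi(t)&\le\Re\sum_\omega A(\omega)e^{-i\omega t}v_+(\omega/\Delta)+C\,\frac{N+\log(2+|t|)}\Delta.\label{eq:maj}
\end{align}
\end{lem}

\begin{proof}
Let $\ell(z)=N'z/2$ in the first case of (H1). In the second, let $\ell$ be the logarithm of the conductor and Gamma factors. In both cases $\ell$ is holomorphic for $\Re z>-\frac12$, and
\[
|\ell'(it)|\lesssim N+\log(2+|t|),\qquad|\ell''(it)|\lesssim1 .
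\]
The function $e^\ell\cL$ is entire of order one, its zeros $i\gamma$ lie on the imaginary axis, and its argument there is constant modulo $\pi$. See \cite[Chapter 5]{IK} for these facts and for the bounds on $\log\cL$ that justify the contour shift below.

Let $\psi$ be an even function with $\hat\psi$ supported in $[-1,1]$, such that $\psi(u)\ge(1+u^2)^{-1}$ on $\R$ and $|\psi(u)|\lesssim(1+|u|)^{-2}$ in every horizontal strip. A multiple of the sum of the Fej\'er kernels centered at $\pm1$ will do. As $\log\cL$ is holomorphic for $\Re z>0$, we may shift the contour to the region of absolute convergence and integrate term by term. For $f\in\{\varphi,\psi\}$ this gives
\begin{equation}\label{eq:shift}
\int\log\cL(it+iu)\,\Delta f(\Delta u)\,du=\sum_\omega A(\omega)e^{-i\omega t}\hat f(\omega/\Delta).
\end{equation}
Thus \eqref{eq:avg} holds with $v_-=\sigma\hat\varphi$.

Let $g(u)=\Re(\sigma\log(iu))=\Re\sigma\,\log|u|-\frac\pi2\Im\sigma\operatorname{sgn}u$. We have $g-g*\varphi\le C\psi$. For $|u|\le1$ this holds because $\Re\sigma\ge0$, so that $g$ is bounded above. For $|u|\ge1$ it follows from Taylor's formula, as $\varphi$ is even and decays rapidly.

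By the Hadamard product, $\Phi(t)+\Re(\sigma\ell(it))$ is an affine function of $t$ plus a sum over $\gamma$ of terms $g(t-\gamma)+\text{(affine)}$. Averaging against $\varphi$ preserves affine functions, and $g(\Delta u)-g(u)$ is constant. Hence
\[
\Phi(t)-\int\Phi(t+u)\Delta\varphi(\Delta u)\,du=\sum_\gamma(g-g*\varphi)(\Delta(t-\gamma))+O(\Delta^{-2})\le C\sum_\gamma\psi(\Delta(t-\gamma))+O(\Delta^{-2}).
\]
The argument of $e^\ell\cL$ jumps by $\pi$ at each zero. So, as distributions,
\[
\pi\sum_\gamma\delta_\gamma=\Re\ell'(it)+\frac d{dt}\Im\log\cL(it).
\]
Differentiating \eqref{eq:shift} in $t$, we obtain
\[
\pi\sum_\gamma\psi(\Delta(t-\gamma))=-\Re\sum_\omega A(\omega)e^{-i\omega t}\frac\omega\Delta\hat\psi\Big(\frac\omega\Delta\Big)+O\Big(\frac{N+\log(2+|t|)}\Delta\Big).
\]
This proves \eqref{eq:maj} with $v_+(x)=\sigma\hat\varphi(x)-C'x\hat\psi(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
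Let $k_0\le k\le n-\nu_0$, and define $j$ by $e^j\le\Delta_k<e^{j+1}$. Then $j\le n-C$ because $\nu_0$ is large. By the first bound on $B$ in (H2), replacing $v_\pm(\omega/\Delta_k)$ by $\sigma\1_{\omega\le e^j}$ changes the contribution of $B$ by $O(1)$. So for $h\in I$,
\begin{equation}\label{eq:B}
\Big|\sum_\omega B(\omega)e^{-i\omega h}v_\pm(\omega/\Delta_k)\Big|\le\Xi+\tfrac12\varrho(h)+C .
\end{equation}

{\it Upper bound.} Take $v=v_+$. By \eqref{eq:maj} and \eqref{eq:B}, $\Phi\le\Phi^*+\frac12\varrho+\Xi+C$ on $I$, for a suitable $C_1$. Proposition \ref{prop:ub} applies.

{\it Lower bound.} Take $v=v_-$, and choose $I'$ in the interior of $I$, disjoint from $\Sigma$. Since $\sum_{\omega\le1}|A(\omega)|\lesssim N$ under (H1), inequality \eqref{eq:maj} with $\Delta=1$ gives $\Phi(t)\le C(N+\log(2+|t|))$ for all $t$. Let $h\in I'$ and $\Delta=\Delta_{n-\nu}$. As $\varphi$ is a Schwartz function, the part of the integral \eqref{eq:avg} with $h+u\notin I$ is at most $o(1)$. Therefore
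\[
\max\Big(0,\sup_I\Phi\Big)\ge\sup_{I'}S_{n-\nu}-\Xi-C ,
\]
and Proposition \ref{prop:lb} applies.
\end{proof}

\section{The families}\label{sec:fam}

We now check (H1)--(H4), decreasing $\delta$ when necessary. When $\cL(ih)$ has period $2\pi$ we apply Theorem \ref{thm:main} to $I=[0,\pi]$ and to $I=[\pi,2\pi]$.

\begin{proof}[Proof of Theorem \ref{thm:mat}]
Take $\cL(z)=\det(1-e^{-z}U)$, so that $\log\cL(z)=-\sum_{k\ge1}k^{-1}\Tr U^ke^{-kz}$. Under Haar measure, the joint moments of total weight at most $N/2$ of the $\Tr U^k$ equal those of $\sqrt k\,\xi_k+\eta_k$, with independent standard Gaussians $\xi_k$ \cite{DS,DE}. For ${\rm U}(N)$ the $\xi_k$ are complex and $\eta_k=0$. For the other two groups the $\xi_k$ are real and $\eta_k=\pm\1_{k\text{ even}}$.

Let $\omega_k=k$, $a_k=-(\Tr U^k-\eta_k)/k$, $b_k=k^{-1/2}$ and $B(k)=-\eta_k/k$. Take $\Sigma=\{0,\pi,2\pi\}$. Then (H1) and (H3) hold, and (H4) is a bound for geometric sums. Finally (H2) follows from
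\begin{equation}\label{eq:even}
\Big|\sum_{k\le x}\frac{e^{-2ikh}}k\Big|\le\log^+\min\Big(x,\frac1{\dist(h,\pi\mathbb Z)}\Big)+C .\qedhere
\end{equation}
\end{proof}

In the arithmetic cases, $p$ runs over the primes or the monic irreducible polynomials, and $|p|$ is the norm. Over $\mathbb Q$ we take $z=s-\frac12$ and $\omega_p=\log p$. Over $\mathbb F_q(T)$ we take $z=(s-\frac12)\log q$ and $\omega_p=\deg p$. The coefficient $a_p$ is the term of the prime $p$ in $\log L$, and $b_p=d|p|^{-1/2}$, with $d=1$ in the hyperelliptic case. The remainder $B$ collects the higher prime powers and, over $\mathbb F_q(T)$, the place at infinity.

All local parameters have modulus at most one. So the first bound on $B$ in (H2) follows from Mertens' estimate, as does the condition on $\sum b_p^2$ in (H3). The part of $B$ not coming from squares of primes is absolutely summable, uniformly in $N$.

\begin{proof}[Proof of Theorems \ref{thm:ff}(a) and \ref{thm:nf}]
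Over $\mathbb Q$, (H1) is assumed. Over $\mathbb F_q(T)$, the Ramanujan conjecture, and the Riemann hypothesis for $L(s,\pi\otimes\chi)$ and $L(s,\pi\times\tilde\pi)$, are theorems of Weil, Deligne and Lafforgue; see \cite{Laf}. For large $N$, $L(s,\pi\otimes\chi)$ is a polynomial in $q^{-s}$ of degree $dN+O(1)$. So (H1) holds here too.

Let $\theta(p)$ be $\chi(p)$ or $p^{-i\tau}$, extended multiplicatively. Then $a_p=\lambda_\pi(p)\theta(p)|p|^{-1/2}$. For positive integers, or monic polynomials, $f$ and $f'$ of norm at most $e^{cN}$,
\begin{equation}\label{eq:orth}
\E\,\theta(f)\overline{\theta(f')}=\1_{f=f'}+O(e^{-cN}).
\end{equation}
This gives (H3), with a model in which the $\theta(p)$ are independent and uniform on the circle. In particular $\bE a_p^2=0$, and we take $\Sigma=\emptyset$.

The Riemann hypothesis for $L(s,\pi\times\tilde\pi)$ gives the prime number theorem
\[
\sum_{p\le X}|\lambda_\pi(p)|^2\log p=X+O(X^{2/3}),\qquad\text{respectively}\qquad\sum_{\deg p=k}|\lambda_\pi(p)|^2=\frac{q^k}k+O(q^{k/2}).
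\]
See \cite[Chapter 5]{IK} for the first. The second uses the assumption on the twists of $\pi$, which ensures that the only pole on $|q^{-s}|=q^{-1}$ is at $q^{-s}=q^{-1}$. Partial summation gives (H4).

The square of $p$ contributes $c_p\theta(p)^2|p|^{-1}e^{-2i\omega_ph}$ to the sum in (H2), with $c_p$ deterministic and $|c_p|\le d$. Group these terms according to the block containing the frequency $2\omega_p$. By \eqref{eq:sob}, the Cauchy--Schwarz inequality and \eqref{eq:orth}, the supremum over $I$ of the modulus of the $j$-th group has expectation at most
\[
C\Big(\sum_{p\text{ in group }j}\frac{(1+\omega_p)^2}{|p|^2}\Big)^{1/2}+Ce^{-cN}\qquad(j\le n-C).
\]
The sum over $j$ is bounded. So (H2) holds, with $\Xi$ a constant plus the sum of these suprema.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ff}(b)]
We have $L(s)=\prod_p\big(1-(\frac Dp)|p|^{-s}\big)^{-1}$, and (H1) is Weil's theorem. Write the indicator of squarefree $D$ as $\sum_{A^2|D}\mu(A)$. Monic polynomials of a given degree at least $\deg f$ are equidistributed modulo $f$. Using this for the cofactor $D/A^2$, and bounding the other $A$ trivially, gives the standard formula
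\[
\E\Big(\frac Df\Big)=\1_{f\text{ is a square}}\prod_{p|f}\frac{|p|}{|p|+1}+O\big(q^{-g}|f|^{1/2}\big).
\]
This is (H3), with a model in which $(\frac Dp)$ equals $0$ with probability $1/(|p|+1)$ and is otherwise a uniform sign. So $\bE a_p^2=\bE|a_p|^2=1/(|p|+1)$. The prime polynomial theorem gives (H4) with $\Sigma=\{0,\pi,2\pi\}$.

The square of $p$ contributes $\frac12(1-\1_{p|D})|p|^{-1}e^{-2i\omega_ph}$. The deterministic part is bounded by $\frac12\varrho(h)+C$, by \eqref{eq:even}. The rest is at most $\sum_{p|D,\ \deg p\le cN}|p|^{-1}$, whose expectation is bounded by the formula above with $f=p^2$. This proves (H2).
\end{proof}

\section{Estimates on increments and barriers}\label{sec:est}

\subsection{Moments}
Say that a polynomial in the $a_p,\bar a_p$ has \emph{length} at most $x$ if its monomials have weight at most $x$ and the moduli of its coefficients add up to at most $e^x$. Lengths add under multiplication. By the counting bound in (H2), a form with bounded $w$ vanishing beyond $\Delta\ge1$ has length $O(\Delta)$. By (H3),
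\begin{equation}\label{eq:transfer}
\E F=\bE F+O(e^{-\delta N/2})\qquad\text{if $F$ has length at most }\delta N/2 .
\end{equation}
In the model, Hoeffding's inequality or the Gaussian Laplace transform gives
\begin{equation}\label{eq:subg}
\bE e^{Z_w(h)}\le\exp\Big(\tfrac12\sum_p|w(\omega_p)|^2b_p^2\Big).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:sup}]
By \eqref{eq:transfer} and \eqref{eq:subg}, $Z=Z_w(h)$ and $Z'/\Delta$ have $2K$-th moments at most $(CKV)^K$. Apply \eqref{eq:sob} to $Z^{2K}$, whose derivative is at most $2K\Delta(Z^{2K}+(Z'/\Delta)^{2K})$ in modulus, and then Markov's inequality.
\end{proof}

\subsection{Gaussian approximation of the increments}
We begin with one block. Write $R=R_j$, $\mathbf Y=\mathbf Y_j$, $G=G_j$ and $\mathcal C=\mathcal C_j$. Note that $R\le e^{j/100}$, and that $R$ is large because $\nu_0$ is.

\begin{lem}\label{lem:poly}
There are real polynomials $Q^-\le\1_{\mathcal C}\le Q^+$, on $\R$ or $\R^2$, such that $Q^\pm(\mathbf Y)$ has length at most $R^{14}e^j$ and
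\[
\bE Q^\pm(\mathbf Y)=(1+O(1/R))\,\P(G\in\mathcal C),\qquad\bE Q^+(\mathbf Y)^2\le4 .
\]
\end{lem}

\begin{proof}
Let $\eta=e^{-R^3}$. This is negligible compared with $\P(G\in\mathcal C)\ge e^{-CR^2}$. Let $\mathcal C^+$ and $\mathcal C^-$ be obtained by moving each face of $\mathcal C$ outward and inward by $R^{-2}$. Let $f^\pm$ be the convolution of $\1_{\mathcal C^\pm}$ with the centered Gaussian density of covariance $R^{-8}{\rm Id}$. Then
\[
f^--\eta\le\1_{\mathcal C}\le f^++\eta ,
\]
and $|f^\pm-\1_{\mathcal C}|\le\eta$ outside the $3R^{-2}$-neighborhood of $\partial\mathcal C$. The density of $G$ varies by a bounded factor within distance $1/R$ of $\mathcal C$. Hence $\E f^\pm(G)=(1+O(1/R))\P(G\in\mathcal C)$.

Write $f^\pm(y)=\int F^\pm(\xi)e^{i\xi\cdot y}d\xi$, where $|F^\pm(\xi)|\le e^{-|\xi|^2/(2R^8)}$. Then $\int|F^\pm|\le R^9$, and restricting to $|\xi|\le R^6$ changes $f^\pm$ by at most $\eta$. For such $\xi$, the characteristic functions of $\mathbf Y$ in the model and of $G$ are equal in the Gaussian case of (H3). In the bounded case they differ by at most
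\[
C|\xi|^3\sum_{p\text{ in block }j}b_p^3\lesssim R^{18}e^{-\delta e^{j-1}}\le R^{-9}\eta .
\]
Hence $\bE f^\pm(\mathbf Y)=\E f^\pm(G)+O(\eta)$.

In the restricted integral, replace $e^{i\xi\cdot y}$ by its Taylor polynomial of degree $K-1$, where $K=2\lfloor R^{13}\rfloor$. We obtain a real polynomial $Q_0^\pm$ with
\[
|Q_0^\pm-f^\pm|\le\eta+\rho,\qquad\rho(y)=R^9(R^6|y|)^K/K! .
\]
Since $K$ is even, $\rho$ is a polynomial. By \eqref{eq:subg}, $\bE\rho(\mathbf Y)^2\le R^{18}(CR^6/\sqrt K)^{2K}\le\eta^2$. So $Q^\pm=Q_0^\pm\pm(2\eta+\rho)$ have the required bounds and moments. Their degree is $K$ and their coefficients are $e^{O(K\log R)}$, so $Q^\pm(\mathbf Y)$ has length $O(Ke^j)\le R^{14}e^j$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:box}]
Let $Q_j^\pm$ be the polynomials of Lemma \ref{lem:poly} evaluated at $\mathbf Y_j$, and let $\Psi=\prod_jQ_j^+$. Any product with one factor $Q_j^\pm$ for each $j$ has length at most
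\[
\sum_{j\le n-\nu_0}e^{0.14(n-j)+j}\le\delta N/4 .
\]

(a) We have the pointwise inequalities
\[
\Psi-\sum_j(Q_j^+-Q_j^-)\prod_{i\ne j}Q_i^+\ \le\ \1_E\ \le\ \Psi .
\]
Take expectations, pass to the model by \eqref{eq:transfer}, and use the independence of the blocks.

For (b) and (c) we need one more estimate. Let $\mathsf p_j=\bE Q_j^+$. If $u\in\mathcal C_j$, then $\log(C/\mathsf p_j)\lesssim\log R_j+u^2\lesssim R_j^2$. Let $W$ be the value at $h$ of a form supported on block $j$ with $|w|\le1$. For $|t|\le1$, apply Jensen's inequality under the probability density $Q_j^+/\mathsf p_j$, then the Cauchy--Schwarz inequality and \eqref{eq:subg}. This gives
\begin{equation}\label{eq:entropy}
\bE\big[Q_j^+e^{tW}\big]\le\mathsf p_j\Big(\frac{\bE[Q_j^+e^{\pm W}]}{\mathsf p_j}\Big)^{|t|}\le\mathsf p_j\Big(\frac C{\mathsf p_j}\Big)^{|t|},
\end{equation}
where $\pm$ is the sign of $t$.

(b) Take $W=e^{-j}Y_j'(h)$ and $t=1/\log(C/\mathsf p_j)$, and use $t^2W^2\le e^{tW}+e^{-tW}$. We get
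\[
\bE[Q_j^+W^2]\lesssim\mathsf p_j\log^2(C/\mathsf p_j)\lesssim\mathsf p_j(\log^2R_j+u^4).
\]
Now bound $\1_E$ by $\Psi$, and use \eqref{eq:transfer} and independence.

(c) Write $\lambda=\lambda_k$ and $\xi=\lambda^{1/3}$. The polynomial $(Z(h)/\lambda)^{2K}$ has length $O(K\Delta_k)$, which is at most $\delta N/4$ if $c_0$ is small. By \eqref{eq:transfer} it suffices to bound $\bE[\Psi(Z(h)/\lambda)^{2K}]$.

The expectation $\bE[\Psi e^{\pm\xi Z(h)}]$ factors over the blocks. On a block $j\le k$, the coefficients of $\xi Z$ are bounded by
\[
t_j=C\lambda^{4/3}e^{(j-n)/2}\le C\lambda^{4/3-100}e^{(j-k)/2}.
\]
By \eqref{eq:subg}, the blocks $j\le s$ contribute a bounded factor. By \eqref{eq:entropy}, the blocks $s<j\le k$ contribute at most $\bE\Psi\cdot\exp(C\sum_jt_jR_j^2)$. This is $O(\mathsf p)$, because $R_j^2\le\lambda^4e^{(k-j)/50}$. The remaining $O(\log\lambda)$ blocks do not appear in $\Psi$, and by \eqref{eq:subg} they contribute at most $\exp(C\xi^2\log\lambda)$. Since $y^{2K}\le(2K)!\,(e^y+e^{-y})$ and $K\asymp\lambda$,
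\[
\bE\big[\Psi(Z(h)/\lambda)^{2K}\big]\lesssim\Big(\frac{2K}{\lambda^{4/3}}\Big)^{2K}e^{C\lambda^{2/3}\log\lambda}\,\mathsf p\lesssim e^{-c\lambda\log\lambda}\,\mathsf p .\qedhere
\]
\end{proof}

\subsection{Ballot estimates}
Let $(W_i)$ be a random walk from $0$ with centered Gaussian steps of variance $\frac12$. We use the classical ballot theorem (see \cite{AR,AS}): for $y,w\ge0$ and $i\ge0$,
\begin{equation}\label{eq:ballot}
\P\Big(\max_{l\le i}W_l\le y,\ W_i\in[y-w-1,y-w]\Big)\lesssim\frac{(1+y)(1+w)}{(1+i)^{3/2}},
\end{equation}
and the left side is at least $c(1+i)^{-3/2}$ when $y=w=0$. The law of $(\Gamma_l)_{l\le i}$ has density $e^{-2\alpha W_i-\alpha^2i}$ with respect to that of $(W_l)_{l\le i}$. Since $(\log x)/x$ decreases for $x\ge e$,
\begin{equation}\label{eq:tilt}
e^{-\alpha^2i}(1+i)^{-3/2}\lesssim e^{-i}\quad(0\le i\le M),\qquad e^{-\alpha^2M}M^{-3/2}\ge ce^{-M}.
\end{equation}

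\begin{proof}[Proof of Lemma \ref{lem:walk}]
Part (b) follows by summing \eqref{eq:ballot} over unit intervals for the endpoint and using \eqref{eq:tilt}.

(a) For an integer $u\ge\beta_i-z-1$, let $E_u$ be the event that $W_l\le\beta_l+3$ for $l<i$ and $W_i\in[u,u+1]$. Let $t\le i$ be the time at which $W$ is largest, and let $y\ge0$ be the integer part of $W_t$. We have $\beta_t\le\beta_i+4\log(1+\min(t,i-t))$. So on $E_u$,
\[
y\le H+4\log(1+\min(t,i-t)),\qquad\text{where }H=\beta_i+|u-\beta_i|+3 .
\]
Seen from time $t$, the walk stays below $0$ both backward and forward, and these two parts are independent. By \eqref{eq:ballot},
\[
\P(E_u)\lesssim\sum_{t}\sum_y\frac{(1+y)(1+y+|u|)}{(1+t)^{3/2}(1+i-t)^{3/2}}\lesssim\frac{H^3}{(1+i)^{3/2}} .
\]
Multiply by $e^{-2\alpha u-\alpha^2i}$, use \eqref{eq:tilt}, and sum over $u$. Since $0.7\le\alpha\le1$, the result is at most
\[
Ce^{-i}\beta_i^3e^{-2\alpha\beta_i}(1+z)^3e^{2z}\lesssim e^{-i-\beta_i+3z}.
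\]

(c) By \eqref{eq:tilt}, it suffices to show that $W$ stays in the corridor with probability at least $cM^{-3/2}$. Let $E$ be the event that $\max_{i\le M}W_i\le0$ and $W_M\ge-1$. Then $\P(E)\ge cM^{-3/2}$. For $0<i<M$ and an integer $w\ge0$, split the walk at time $i$, reversing time if $i>M/2$. Apply \eqref{eq:ballot} to the longer piece, and either \eqref{eq:ballot} or the Gaussian tail bound to the shorter one. This gives
\[
\P\big(E,\ W_i\in[-w-1,-w]\big)\lesssim\frac{1+w}{M^{3/2}}\min\Big(\frac{1+w}{d_i^{3/2}},\ e^{-(w-1)_+^2/d_i}\Big).
\]
By the first bound, the probability that $E$ occurs and $W_i>-d_i^{1/10}$ for some $i$ with $d_i\ge d_*$ is $O(d_*^{-1/5}M^{-3/2})$. Fix $d_*$ so that this is at most $\P(E)/3$. By the second bound, the probability that $E$ occurs and $W_i<-C_*(1+d_i)$ for some $i$ is at most $\P(E)/3$, if $C_*$ is large. Taking also $C_*\ge d_*^{1/10}$, the walk stays in the corridor on the rest of $E$.
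\end{proof}

\end{document}
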